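\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\e{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Blow up without vacuum for Euler--Korteweg]{Blow up without vacuum for the Euler--Korteweg system in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Euler--Korteweg system on $\R^3$. Any capillarity law can be modified, by an arbitrarily small amount in the uniform norm and on an arbitrarily short interval of densities, so that the following holds. For every pressure law, some smooth finite energy solution blows up in finite time while its density stays in that interval. The velocity and the density gradient grow like $(T-t)^{-1/2}$.
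\end{abstract}

\maketitle

\section{Introduction}

We study the Euler--Korteweg system
\begin{equation}\label{ek}
\left\{
\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_tu+u\cdot\nabla u+\nabla g(\rho)=\nabla\Big(K(\rho)\Delta\rho+\tfrac12K'(\rho)|\nabla\rho|^2\Big),
\end{aligned}
\right.\qquad x\in\R^3 .
\end{equation}
It describes an inviscid fluid with capillarity $K>0$ and pressure $P$, where $P'=\rho g'$; see \cite{DS}. Throughout, $K$ and $g$ are $C^\infty$ on $(0,\infty)$ and $\rho$ tends to a constant $\bar\rho>0$ at infinity. The two classical laws are constant capillarity and the quantum law $K=1/(4\rho)$.

The system is invariant under the time reversal $(t,u)\mapsto(-t,-u)$. It conserves the energy
\[
E=\int\tfrac12\rho|u|^2+\tfrac12K(\rho)|\nabla\rho|^2+\Gamma(\rho),\qquad \Gamma''=g',\quad\Gamma(\bar\rho)=\Gamma'(\bar\rho)=0 .
\]
When $g$ is constant, it is also invariant under $(\rho,u)\mapsto(\rho,\lambda u)(\lambda^2t,\lambda x)$. The energy is supercritical for this scaling.

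\medskip

We first recall what is known about smooth solutions. Benzoni-Gavage, Danchin and Descombes \cite{BDD} proved local well posedness away from vacuum for general $K$ and $g$. Audiard and Haspot \cite{AH} proved global existence for small, localized, irrotational data when $g'(\bar\rho)>0$. Audiard \cite{Aud} estimated the lifespan in the presence of a small vorticity.

Much more is known for the quantum law. There the Madelung transform turns irrotational flows into solutions of a semilinear Schr\"odinger equation \cite{CDS}, which leads to global weak solutions \cite{AM} and to examples of singularities. Vacuum can appear in finite time \cite{Aud}. The density can become unbounded for focusing pressures \cite{Gla}, and in high dimension for defocusing ones \cite{MRRS,OAI}. For the quantum law these are the only possibilities. Indeed a bounded solution of a smooth semilinear Schr\"odinger equation stays smooth, by the tame product estimates and Gronwall's lemma.

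\medskip

For general $K$ the system is quasilinear, and the blow up criterion of \cite{BDD} leaves a third possibility open. Can derivatives blow up while the density stays in a compact subset of $(0,\infty)$? Without capillarity this is the usual formation of shocks, which dispersion is expected to prevent. We know of no example of such a singularity in the literature. We show that it occurs for a set of capillarity laws which is dense for the uniform distance. A more precise description is given in Theorem \ref{precise}.

\begin{thm}\label{main}
Let $K_0$ be a smooth positive capillarity law and let $0<\delta<\bar\rho$. There is a smooth positive law $K$ with
\[
\sup|K-K_0|\le\delta,\qquad K=K_0\ \text{ outside }(\bar\rho-\delta,\bar\rho+\delta),
\]
and with the following property. For every $g$, system \eqref{ek} has an irrotational solution $(\rho-\bar\rho,u)\in C([0,T);H^\infty(\R^3))$, with $T<\infty$, such that $|\rho-\bar\rho|\le\delta$ on $[0,T)\times\R^3$ and
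\[
\|u(t)\|_{L^\infty}\sim\frac{c_1}{\sqrt{T-t}},\qquad
\|\nabla\rho(t)\|_{L^\infty}\sim\frac{c_2}{\sqrt{T-t}}\qquad\text{as }t\to T,
\]
for some $c_1,c_2>0$. The data can be taken arbitrarily small in $H^1\times L^2$.
\end{thm}

\begin{rem}
One may take for $K_0$ the constant law or the quantum law. So the regularity property of quantum hydrodynamics recalled above is lost under uniformly small perturbations. The theorem does not decide what happens for the constant law itself, and we make no claim on the stability of the blow up.
\end{rem}

\begin{rem}
The laws of Theorem \ref{main} oscillate. If closeness to $K_0$ is not required, there is also an almost explicit law which is real analytic on the range of the profile; see Remark \ref{analytic}.
\end{rem}

\begin{rem}
For $K=1/(4\rho)+h'(\rho)^2$, the function $\psi=\sqrt\rho\,e^{i\phi}$, where $u=\nabla\phi$, solves the quasilinear equation
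\[
i\partial_t\psi+\tfrac12\Delta\psi+\psi\,h'(|\psi|^2)\Delta h(|\psi|^2)=g(|\psi|^2)\psi .
\]
Take $K_0=1/(4\rho)+1$. We obtain functions $h$, with $h'$ uniformly close to $1$, for which this equation has blow up solutions whose modulus stays close to a positive constant.
\end{rem}

\section{Preliminaries}

\subsection{Local theory}
If $(\rho,u)$ solves \eqref{ek}, then $(\bar\rho\,\rho,\lambda u)(t,x/\lambda)$ solves the system with laws $\lambda^4\bar\rho^{-1}K(\cdot/\bar\rho)$ and $\lambda^2g(\cdot/\bar\rho)$. We therefore assume from now on that $\bar\rho=1$ and $K_0(1)=1$. We also normalize $g(1)=0$. We use the following form of the main theorem of \cite{BDD}.

\begin{pro}[\textbf{Local well posedness}, \cite{BDD}]\label{local}
Let $s>5/2$ and $(\rho_0-1,u_0)\in H^{s+1}\times H^s$, with $\inf\rho_0>0$. There is a unique maximal solution with $(\rho-1,u)\in C([0,T^*);H^{s+1}\times H^s)$. If $\rho$ stays in a compact subset of $(0,\infty)$ and $\nabla\rho,\nabla^2\rho,\nabla u$ stay bounded on $[0,T^*)$, then $T^*=\infty$.
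\end{pro}

In particular $H^\infty$ regularity persists. Radial symmetry persists by uniqueness. Irrotationality persists because the vorticity solves a linear transport equation.

\subsection{A complex formulation}
For $u=\nabla\phi$, the second equation of \eqref{ek} integrates to
\begin{equation}\label{bern}
\partial_t\phi+\tfrac12|\nabla\phi|^2+g(\rho)=K(\rho)\Delta\rho+\tfrac12K'(\rho)|\nabla\rho|^2 .
\end{equation}
Following \cite{BDD}, define $\ell(\rho)=\int_1^\rho\sqrt{K(s)/s}\,ds$, $a(\ell)=\sqrt{\rho K(\rho)}$ and $G(\ell)=g(\rho)$. Then $a\nabla\rho=\rho\nabla\ell$, and the right side of \eqref{bern} equals $a\Delta\ell+\frac12|\nabla\ell|^2$. In terms of $Z=\phi+i\ell$, the system becomes
\begin{equation}\label{Z}
\mathcal N(Z):=\partial_tZ+\tfrac12\nabla Z\cdot\nabla Z+i\,a(\im Z)\Delta Z+G(\im Z)=0 .
\end{equation}
The dot product is complex bilinear. Proposition \ref{local} solves \eqref{Z} for data in $H^\infty$, since $\phi$ is recovered by integrating \eqref{bern} in time.

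\subsection{Self-similar profiles}
We reverse time, so that the singularity is at $t=0$ and the solution lives in $t>0$. Set
\[
y=\frac{|x|}{\sqrt t},\qquad\Lambda=t+|x|^2,\qquad\sigma=\frac t\Lambda=\frac1{1+y^2}.
\]
The pair $\rho=R(y)$, $\phi=\omega\log t+\Phi(y)$ solves the system with $g=0$ if and only if
\begin{equation}\label{prof}
(y^2R\Phi')'=\tfrac12y^3R',\qquad
\omega-\tfrac12y\Phi'+\tfrac12\Phi'^2=\frac{\sqrt{K(R)}}{y^2}\Big(y^2\sqrt{K(R)}\,R'\Big)' .
\end{equation}
We call a solution of \eqref{prof} an \emph{admissible profile} if
\begin{itemize}
\item $R$ and $\Phi-\omega\log(1+y^2)$ are $C^\infty$ functions of $\sigma\in[0,1]$;
\item $R$ is positive and nonconstant, and $R(\infty)=1$.
\end{itemize}
Smoothness at $\sigma=0$ is the main constraint. A general solution of \eqref{prof} has a tail which oscillates like $e^{icy^2}$, and such a tail would prevent the data from being in $H^\infty$.

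\begin{pro}[\textbf{Existence of profiles}]\label{profile}
For every $\delta>0$ there are an interval $I=[1,\rho_1]$ with $1<\rho_1<1+\delta$, a function $K\in C^\infty(I)$ with $|K-1|\le\delta$, and an admissible profile for $K$ with values in $I$.
\end{pro}

\section{Precise statement of the result}

\begin{thm}\label{precise}
Assume that $K$ has an admissible profile $(\omega,R,\Phi)$. Let $I'$ be an open interval containing the closure of the range of $R$, and let $g$ be any smooth function. Then \eqref{ek} has a radial irrotational solution $(\rho-1,u)\in C([0,T);H^\infty)$, with $T<\infty$, which has the following properties. We write $\tau=T-t$.

\noindent 1) Decomposition of the solution:
\[
\rho=R\Big(\frac{|x|}{\sqrt\tau}\Big)+\tilde\rho,\qquad
u=-\frac1{\sqrt\tau}\,\Phi'\Big(\frac{|x|}{\sqrt\tau}\Big)\frac x{|x|}+\tilde u,
\]
where $\tilde\rho,\nabla\tilde\rho,\tilde u$ are bounded on $[0,T)\times\R^3$.

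\noindent 2) No vacuum and no implosion: $\rho$ takes its values in $I'$.

\noindent 3) Blow up at one point: the solution is smooth up to $t=T$ for $x\ne0$, and
\[
\sqrt\tau\,\|u(t)\|_{L^\infty}\to\|\Phi'\|_{L^\infty}>0,\qquad
\sqrt\tau\,\|\nabla\rho(t)\|_{L^\infty}\to\|R'\|_{L^\infty}>0 .
\]
The data can be taken arbitrarily small in $H^1\times L^2$.
\end{thm}

\textbf{Sketch of the proof.} For profiles of small amplitude, \eqref{prof} is a forced oscillator whose frequency depends on $K(R)$. We have to bring this oscillator to rest. The profile oscillates while drifting slowly downwards, so at each turn it reaches densities that it has not met before. There we are free to choose $K$, and we insert a small bump which removes a little of the amplitude. The gains form a harmonic series, so finitely many bumps suffice.

Choosing the nonlinearity to fit the solution is in the spirit of Tao \cite{Tao}. Using a small resonant perturbation to change the behaviour at infinity goes back to von Neumann and Wigner \cite{NW}.

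Given the profile, we correct it to all orders to account for the pressure and for a spatial cut-off. We then solve the equation starting from the singular time, by a compactness argument as in Merle \cite{Mer} and the weighted energies of \cite{BDD}.

Sections \ref{damp} and \ref{constr} prove Proposition \ref{profile}. Section \ref{lin} inverts the linearized operator and Section \ref{app} builds the approximate solution. Section \ref{en} contains the energy estimates, and Section \ref{concl} concludes.

\section{Damping of the oscillating tail}\label{damp}

\subsection{The reduced system}
We look for a profile with $R=1+\e r$ and $\omega=-\e/4$. Put
\[
\mu=K(R)^{-1/2},\qquad\Xi=y^2R\Phi'/\e,\qquad\Pi=y^2r'/\mu .
\]
Then \eqref{prof} reads
\begin{equation}\label{sys}
r'=\frac{\mu\Pi}{y^2},\qquad\Xi'=\frac{y\mu\Pi}2,\qquad\Pi'=\mu y^2b_\e,
\end{equation}
where
\[
b_\e=-\frac14-\frac\Xi{2yR}+\frac{\e\,\Xi^2}{2y^4R^2}.
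\]
We will always have $\mu=1$ for $r$ near $r(0)$. With $\Psi'=\Xi/y^2$, the system near the origin is then the radial form of a semilinear elliptic system in $\R^3$:
\[
\Delta\Psi=\tfrac12y\,r',\qquad\Delta r=-\frac14-\frac{y\Psi'}{2R}+\frac{\e\Psi'^2}{2R^2}.
\]
By Volterra iteration and elliptic regularity, each value of $r(0)$ gives a unique smooth radial solution $(r,\Xi,\Pi)$, which depends smoothly on $(\e,r(0))$. We call it the \emph{regular solution}.

In the rest of this section $\e=0$, and we write $\mu=1-\beta$. We use $\zeta=y^2/4$ as time, and a dot denotes $d/d\zeta$. With $w=\Pi+i(\Xi+y/2)$, the regular solution solves
\begin{equation}\label{red}
\dot w=i\mu w+\frac iy,\qquad\dot r=\frac{2\mu\re w}{y^3},\qquad w(0)=0 .
\end{equation}
Since $\dot y=2/y$, it follows that
\begin{equation}\label{drift}
\frac d{d\zeta}\Big(r-\frac{2\im w}{y^3}\Big)=-\frac2{y^4}+\frac{12\im w}{y^5}.
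\end{equation}
For $\mu=1$, the nonoscillating solution of the equation for $w$ is
\begin{equation}\label{wstar}
w_*=-i\int_\zeta^\infty\frac{e^{i(\zeta-s)}}{2\sqrt s}\,ds=-\frac1y\int_0^\infty e^{-s}\Big(1-\frac{is}\zeta\Big)^{-1/2}ds .
\end{equation}
Thus $\re w_*<0$ and $|w_*|\le1/y$. Moreover $yw_*=-1+O(y^{-2})$ is a smooth function of $y^{-2}\ge0$. The tail is $z=w-w_*$, and it satisfies
\begin{equation}\label{z}
\dot z=i\mu z-i\beta w_* .
\end{equation}

\begin{lem}\label{free}
If $\beta=0$, then $z=\frac{\sqrt\pi}2e^{i(\zeta+\pi/4)}$. Moreover $r$ has a limit $r(\infty)$, and $r(\zeta)>r(\infty)$ for all $\zeta\ge0$.
\end{lem}

\begin{proof}
The formula for $z$ is Fresnel's integral. By \eqref{wstar} and Taylor's formula, $-y\re w_*\ge1-3/(4\zeta^2)$. Rotating the contour gives $|\int_\zeta^\infty s^{-3/2}e^{is}ds|\le\zeta^{-3/2}$. Since $\dot r=\frac14\zeta^{-3/2}\re w$, the limit exists and
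\[
r(\zeta)-r(\infty)\ge\frac1{8\zeta}\Big(1-\frac1{4\zeta^2}-\sqrt{\frac\pi\zeta}\Big)>0\qquad\text{for }\zeta\ge7/2 .
\]
It remains to check that $r$ decreases on $[0,7/2]$. On $(0,\pi]$ we have $\re w=-\int_0^\zeta\sin(\zeta-s)(2\sqrt s)^{-1}ds<0$. On $[\pi,7/2]$ both $\re z$ and $\re w_*$ are negative.
\end{proof}

Consequently, for $\beta=0$, there are arbitrarily late local minima of $r$ which lie below all earlier values of $r$.

\subsection{Large amplitudes}
In the next two lemmas $\beta$ is a function of $r$, and $\delta>0$ is smaller than an absolute constant.

\begin{lem}\label{large}
There is an absolute constant $M$ with the following property. For every $Y$ there are $\beta\in C_c^\infty(\R)$, vanishing near $r(0)$, with $0\le\beta\le\delta$, and a time at which $y\ge Y$ and $y|w|\le M$. At this time, $\supp\beta$ and all the earlier values of $r$ lie above $r-CMy^{-4}$, where $C$ is absolute.
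\end{lem}

\begin{proof}
Write $w=|w|e^{i\theta}$ and $N=y|w|$. By \eqref{red} and \eqref{z},
\begin{equation}\label{polar}
\frac{d|w|}{d\zeta}=\frac{\sin\theta}y,\qquad\dot\theta=\mu+\frac{\cos\theta}N,\qquad\dot r=\frac{2\mu N\cos\theta}{y^4},
\end{equation}
\begin{equation}\label{gain}
\frac{d|z|^2}{d\zeta}=2\beta\im(\bar ww_*)=\frac{2\beta N}{y^2}\big(\sin\theta+O(y^{-2})\big).
\end{equation}
We will fix a large number $L$. The constants $c,C$ below do not depend on $L,M,\delta$. Put $\kappa=\delta+1/M$, which is small.

\medskip

\textbf{One turn.} Consider a full turn of $\theta$, starting with $N\ge M/2$ and $|w|\le C$. Then $1/y=O(\kappa)$, and $N$ varies by $O(1)$ during the turn. Hence $\dot\theta=1+O(\kappa)$, and the turn lasts $2\pi(1+O(\kappa))$. Since $\sin\theta$ has mean zero, the increment of $|w|$ is $O(\kappa/y)$. Using \eqref{drift}, we find the increments
\begin{equation}\label{turn}
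\Delta N=O(\kappa),\qquad\Delta r=-4\pi y^{-4}(1+O(\kappa)).
\end{equation}
These estimates use nothing about $\beta$ except $|\beta|\le\delta$.

\medskip

\textbf{Choice of the bumps.} A \emph{cycle} is a turn from one local maximum of $r$ to the next. Let $y_n,N_n$ be the values at the start of cycle $n$, and let $m_n$ be the minimum of $r$ in that cycle. As cycle $0$ we take a late cycle of the solution with $\beta=0$, such that $m_0$ is below all earlier values of $r$, $N_0\ge2M$ and $y_0\ge Y$.

Fix $\Theta\in C_c^\infty((-1,L))$ with $0\le\Theta(s)\le(2+s)^{-1/2}$ and with equality on $[0,L-1]$. Then
\begin{equation}\label{theta}
\int_0^\infty\frac{\Theta(s)}{\sqrt s}\,ds\ge\log\frac L2,\qquad
\sup_p\int_{-\infty}^p\frac{\Theta(s)}{\sqrt{p-s}}\,ds\le\pi,\qquad
\int\Theta\le4\sqrt L .
\end{equation}
Let $n\ge1$. Assume that $N_n\ge M$ and that $|z|\le1$ at the start of cycle $n$, so that $N_n\le2y_n$. Set $h_n=1/(LN_ny_n^4)$. We add to $\beta$ the bump $\delta\,\Theta((r-p)/h_n)$, where
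\[
m_{n-1}-6\pi y_n^{-4}\le p\le m_{n-1}-2\pi y_n^{-4}.
\]
Its support has length $O(\kappa y_n^{-4})$. It lies below all earlier values of $r$ and below all earlier bumps, so the past of the solution is unchanged.

The resulting minimum $m_n(p)$ is continuous in $p$. By \eqref{turn}, it belongs to the interval allowed for $p$. We can therefore choose $p$ such that $p=m_n(p)$.

\medskip

\textbf{Gain in one cycle.} Put $A=N_ny_n^{-4}$. On the lower arc $\sin\theta\le-1/2$, \eqref{polar} gives $|\dot r|\le C\sqrt{A(r-m_n)}$. Also $Lh_n=A/N_n^2$, so this arc crosses the whole interval $[m_n,m_n+Lh_n]$. By \eqref{theta},
\begin{equation}\label{good}
\int_{\text{lower arc}}\beta\,d\zeta\ge c\,\delta\sqrt{h_n/A}\,\log(L/2).
\end{equation}

The rest of the cycle consists of two arcs, each adjacent to a local maximum $\bar m\le m_n+CA$. On such an arc $|\dot r|\ge c\sqrt{A(\bar m-r)}$. By \eqref{turn}, the bumps met on it have indices $k$ with $n-CN_n\le k\le n$, and they are at least $2\pi y_n^{-4}$ apart. For these $k$, \eqref{turn} and $N_n\le2y_n$ show that $N_k/N_n$ and $y_k/y_n$ are $1+O(\kappa)$. Thus $h_k\le2h_n$.

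At most one of these bumps comes within $y_n^{-4}$ of $\bar m$. For it we use the second bound in \eqref{theta}, and for the others we use the third:
\[
\int_{r<\bar m}\frac{\beta(r)\,dr}{\sqrt{\bar m-r}}\le C\delta\sqrt{h_n}+C\sum_{1\le j\le CN_n}\frac{\delta h_n\sqrt L}{\sqrt{jy_n^{-4}}}\le C\delta\sqrt{h_n}.
\]
So the two upper arcs contribute at most $C\delta\sqrt{h_n/A}$ to $\int\beta\,d\zeta$. Now $\sqrt{h_n/A}=1/(N_n\sqrt L)$. By \eqref{gain} and \eqref{good}, the increment of $|z|^2$ over the cycle satisfies
\[
\Delta|z|^2\le-\frac{\delta\,\big(c\log(L/2)-C\big)}{\sqrt L\,y_n^2}\le-\frac\delta{\sqrt L\,y_n^2},
\]
once $L$ is fixed large enough. In particular the assumption $|z|\le1$ propagates.

Since $y_n^2\le y_0^2+Cn$, the series $\sum y_n^{-2}$ diverges. The construction must therefore stop, which means that some cycle $n$ starts with $N_n<M$. Its starting time has the required properties.
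\end{proof}

\subsection{Bounded amplitudes}

\begin{lem}\label{bounded}
For every $0<\eta\le1/4$ and every $Y$, there are $\beta\in C_c^\infty(\R)$, vanishing near $r(0)$, with $|\beta|\le\delta$, and $y_1\ge Y$ such that
\[
y_1|z(y_1)|\le\eta,\qquad r(y)>r(y_1)\ \text{ for }y<y_1,\qquad\supp\beta\subset(r(y_1),\infty).
\]
\end{lem}

\begin{proof}
Let $\zeta_*=y_*^2/4$ be the time given by Lemma \ref{large}, with $Y$ very large. We will work on an interval $[\zeta_*,\zeta_*+S]$ whose length does not depend on $Y$. Put $\xi=\frac12y_*^4(r-r(\zeta_*))$ and $V=y_*z$. Up to errors which tend uniformly to $0$ as $Y\to\infty$, the system is
\begin{equation}\label{frozen}
\dot V=i\mu V+i\beta,\qquad\dot\xi=\mu(\re V-1).
\end{equation}
Whatever $\beta$ is, \eqref{frozen} implies that $|V|$ changes at speed at most $\delta$, and that $\xi-\im V$ decreases at speed $1$. The exact system has the same properties up to $o(1)$.

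At time $\zeta_*$ we have $|V|\le M+1$, while the past values of $\xi$ and the bumps lie in $\{\xi\ge-CM\}$. Hence, after a time $O(M)$, the orbit has passed below these bumps and does not return to them. At that point $|V|\le B$, with $B$ depending only on $M$. The motion is then free, and a new bump placed far enough down does not change the past.

\medskip

\textbf{One more bump reduces the amplitude.} A free orbit of \eqref{frozen} with amplitude $|V|=N>0$ is, up to translations,
\[
V=Ne^{i\vartheta},\qquad\xi=\xi_N(\vartheta):=N\sin\vartheta-\vartheta .
\]
Insert a bump $s\beta_1(\xi)$, with $\beta_1\in C_c^\infty$. Since $d|V|/d\zeta=\beta\sin(\arg V)$, the orbit leaves the bump with amplitude
\begin{equation}\label{mel}
N+s\int_\R\beta_1(\xi_N(\vartheta))\sin\vartheta\,d\vartheta+O(s^2).
\end{equation}

We claim that the integral is nonzero for some $\beta_1$. If $N\le1$, this is clear because $\xi_N$ is strictly monotone. Let $N>1$. The critical points of $\xi_N$ are nondegenerate. Its local minima have $\sin\vartheta<0$ and distinct critical values. The image of the measure $\sin\vartheta\,d\vartheta$ under $\xi_N$ has density
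\[
\sum_{\xi_N(\vartheta)=\xi}\frac{\sin\vartheta}{|\xi_N'(\vartheta)|}.
\]
This tends to $-\infty$ as $\xi$ decreases to a local minimum value. Indeed, regular preimages give bounded terms, and a local maximum at the same level only affects smaller values of $\xi$. The claim follows.

Choosing $s$ small and of the right sign, we get a bump of size at most $\delta$ which strictly reduces the amplitude. It may be translated down by any multiple of $2\pi$, since $\xi_N(\vartheta+2\pi)=\xi_N(\vartheta)-2\pi$. By continuity, the same bump reduces all nearby amplitudes by a fixed amount, for orbits starting with $\arg V=0$ at the same point.

Cover $[\eta/2,B]$ by finitely many such neighbourhoods. We obtain $c_0>0$ such that every amplitude in this interval can be reduced by $c_0$ in a bounded time, with a bump from a finite list. For $Y$ large, the exact system gains at least $c_0/2$ in the same way. After a bounded number of steps we have $|V|\le\eta/2$. From then on $\xi$ is strictly decreasing. After a further bounded time it is below all its earlier values and all the bumps.
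\end{proof}

\section{Construction of the profile}\label{constr}

We now prove Proposition \ref{profile}. For $y\ge y_1$ the function $r$ will be strictly decreasing, and will only take new values. In this region we may therefore prescribe $\mu$ as a function of $y$.

\medskip

\textbf{Removing the tail for $\e=0$.} Let $\zeta_1=y_1^2/4$ and $\zeta_2=y_2^2/4=\zeta_1+2\pi$. Fix a nonzero function $0\le\chi_1\in C_c^\infty((0,2\pi))$. For $y\ge y_1$ take $\mu=1-\gamma_c$, where $c\in\R^2$ and
\[
\gamma_c(\zeta_1+s)=\chi_1(s)(c_1\cos s+c_2\sin s).
\]
By \eqref{z}, $y_1z(y_2)$ is a smooth function of $(c,\,y_1z(y_1),\,1/\zeta_1)$ near the origin, where it vanishes. Its derivative in $c$ at the origin is
\[
c\mapsto i\int_0^{2\pi}e^{-is}\chi_1(s)(c_1\cos s+c_2\sin s)\,ds .
\]
This map is invertible, because the Gram matrix of $\cos$ and $\sin$ for the weight $\chi_1$ is positive definite.

Apply Lemma \ref{bounded} with $\eta$ small and $Y$ large. The implicit function theorem gives $c^0$ such that $|\gamma_{c^0}|\le\delta$ and $z(y_2)=0$, with $\partial_cz(y_2)$ invertible at $c^0$. It also gives $y|z|\le1/2$ on $[y_1,y_2]$. In particular $\Pi<0$ for $y\ge y_1$.

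Let $(r_*,\Xi_*,\Pi_*)$ be the solution with $\mu=1$, $w=w_*$ and $r_*(\infty)=0$. After translating $r$ and $\beta$, our solution equals this one for $y\ge y_2$.

\medskip

\textbf{The outer solution for $\e>0$.} By \eqref{wstar}, the functions $r_*$, $\Xi_*/y$ and $y\Pi_*$ are smooth in $y^{-2}\ge0$, and
\[
r_*=\frac1{2y^2}+O(y^{-4}),\qquad\Xi_*=-\frac y2+O(y^{-3}),\qquad y\Pi_*=-1+O(y^{-2}).
\]
We keep $r_*$ and $\Xi_*$ unchanged for $\e>0$. Evaluated on them,
\[
b_\e=-\frac14+\frac14\Big(1-\frac\e{2y^2}\Big)+\frac\e{8y^2}+O(y^{-4})=O(y^{-4}),
\]
and $y^4b_\e$ is smooth in $(y^{-2},\e)$. For $y\ge y_1$, define $\Pi_\e<0$ and $\mu_\e$ by
\begin{equation}\label{outer}
\Pi_\e^2=-2\int_y^\infty s^4r_*'(s)\,b_\e(s)\,ds,\qquad\mu_\e=\frac{y^2r_*'}{\Pi_\e}.
\end{equation}
The function $y^2\Pi_\e^2$ is smooth in $(y^{-2},\e)$, and equals $y^2\Pi_*^2>0$ at $\e=0$. So for small $\e$ the definition makes sense, $\mu_\e$ is smooth in $(y^{-2},\e)$, and $\mu_0=1$. Differentiating \eqref{outer} shows that $(r_*,\Xi_*,\Pi_\e)$ solves \eqref{sys} with $\mu=\mu_\e$.

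\medskip

\textbf{Matching.} Let $\chi_2$ be a smooth function which vanishes near $y_1$ and equals $1$ near $[y_2,\infty)$. Consider the regular solution of \eqref{sys} with $r(0)$ increased by a parameter $\alpha$, and with
\[
\mu=1-\beta(r-\alpha)\ \text{ for }y\le y_1,\qquad
\mu=1-\gamma_c+\chi_2(\mu_\e-1)\ \text{ for }y\ge y_1 .
\]
We require that $(r,\Xi,\Pi)=(r_*,\Xi_*,\Pi_\e)$ at $y_2$. This holds at $(\e,\alpha,c)=(0,0,c^0)$. When $\e=0$, changing $\alpha$ only translates $r$, while $\partial_c(\Xi,\Pi)(y_2)$ is invertible. By the implicit function theorem, the matching is possible for all small $\e>0$, with $(\alpha,c)\to(0,c^0)$ as $\e\to0$.

By continuity, we still have $r'<0$ on $[y_1,\infty)$ and $r>r(y_1)$ on $[0,y_1)$. Both formulas give $\mu=1$ for $r$ near $r(y_1)$. Hence $\mu$ is a single valued smooth function of $r\in(0,\max r]$. It is also smooth at $r=0$, because $r_*$ is a local diffeomorphism of the variable $y^{-2}$ there.

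Set $K(1+\e r)=\mu^{-2}$. Then $|K-1|\le C\delta$, and $R=1+\e r$ takes values in $[1,1+O(\e)]$. Finally
\[
y\Phi'=\frac{\e\,\Xi}{yR}
\]
is smooth in $y^{-2}\ge0$ and tends to $-\e/2=2\omega$. So $\Phi-\omega\log(1+y^2)$ is smooth at $\sigma=0$. Smoothness at $\sigma=1$ holds because smooth radial functions are smooth functions of $y^2$. Since $\delta$ is arbitrary, Proposition \ref{profile} is proved.\qed

\begin{rem}[An analytic law]\label{analytic}
Formula \eqref{outer} can also be used on the whole half line. For a real parameter $c$, replace $(r_*,\Xi_*)$ by
\[
\Xi=-\frac y2(1-\sigma)^2(1+2\sigma+c\sigma^2),\qquad
r=\frac12\int_0^\sigma\big(1+2s+(12-3c)s^2+8cs^3\big)ds .
\]
These satisfy $\Xi'=\frac12y^3r'$ and have the same expansions at infinity as before. At $\e=0$, \eqref{outer} gives $\Pi^2|_{y=0}=(c-6)/12$. For $c=6$ it gives
\[
K=\frac{\Pi^2}{y^4r'^2}=\frac{3+4\sigma-4\sigma^2+48\sigma^3-36\sigma^4}{4(1+2\sigma-6\sigma^2+48\sigma^3)^2}>0\qquad\text{on }[0,1].
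\]
For small $\e>0$, choose $c$ near $6$ so that $\Pi^2|_{y=0}=0$. Then $\Pi^2$ is $\sigma(1-\sigma)^3$ times a positive analytic function on $[0,1]$, and $dr/d\sigma>0$. We obtain a monotone admissible profile, and $K$ is real analytic on its range.
\end{rem}

\section{Linearization around the profile}\label{lin}

From now on $K$ has an admissible profile. The corresponding solution of \eqref{Z} with $G=0$ has the form
\[
Z_0=\omega\log\Lambda+f_0(\sigma),\qquad f_0\in C^\infty([0,1]).
\]
Put $\ell_0=\im Z_0$ and $a_0=a(\ell_0)$. The linearized operator is
\[
\mathcal LW=\partial_tW+\nabla Z_0\cdot\nabla W+ia_0\Delta W+ia'(\ell_0)\Delta Z_0\,\im W .
\]
Let $\mathcal P_j$ be the space of finite sums of functions $\Lambda^j(\log\Lambda)^kf(\sigma)$, with $k\ge0$ and $f\in C^\infty([0,1];\C)$. We have $|x|^2=\Lambda(1-\sigma)$ and
\[
\partial_t(\Lambda^\nu f)=\Lambda^{\nu-1}\big(\nu f+(1-\sigma)f'\big),\qquad
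\nabla(\Lambda^\nu f)=2x\Lambda^{\nu-1}(\nu f-\sigma f').
\]
So $\partial_t$ and $\Delta$ map $\mathcal P_j$ into $\mathcal P_{j-1}$, and $\nabla\mathcal P_j\cdot\nabla\mathcal P_k\subset\mathcal P_{j+k-1}$.

\begin{lem}\label{onto}
For every $j\ge1$, the map $\mathcal L:\mathcal P_j\to\mathcal P_{j-1}$ is onto.
\end{lem}

\begin{proof}
The operator $\mathcal L$ is only $\R$-linear. We identify $\C$ with $\R^2$, write $J$ for the skew matrix representing multiplication by $i$, and complexify. For $F\in C^\infty([0,1];\C^2)$ and $\nu\in\C$, consider the ordinary differential equation
\begin{equation}\label{nu}
\mathcal L\big(\Lambda^\nu f(\sigma)\big)=\Lambda^{\nu-1}F(\sigma).
\end{equation}
We show that it has a solution $f_\nu\in C^\infty([0,1];\C^2)$ which is meromorphic in $\nu$.

\medskip

\textbf{The region $y\le1$.} Write $\Lambda^\nu f=t^\nu H(y)$. Then \eqref{nu} is a radial elliptic system for $H$, with smooth coefficients and principal part $a_0J\Delta$. By Volterra iteration, each $H(0)\in\C^2$ gives a unique smooth radial solution, and this solution is entire in $\nu$.

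\medskip

\textbf{The region $y\ge1$.} Write $\Lambda^\nu f=|x|^{2\nu}h(s)$, with $s=t/|x|^2\in[0,1]$. The equation becomes
\[
4a_0s^2Jh''+(1+sB_1)h'+B_0h=\tilde F .
\]
The matrices $B_0,B_1$ and the source $\tilde F$ are smooth in $s$ and entire in $\nu$. Given $h(0)\in\C^2$, the equation determines a unique formal power series in $s$, with coefficients entire in $\nu$. We sum it by Borel's lemma, holomorphically for $\nu$ in a given disc. It remains to solve the equation for a source which is flat at $s=0$.

For this, set $X=(h,v)$ with $v=h'+B_0(0)h$. Then $h'=O(|X|)$ and
\[
v'=\frac{J}{4a_0s^2}(v-\tilde F)+O(s^{-1}|X|).
\]
Since $J$ is skew and $a_0$ is real, the propagator of the homogeneous system satisfies $|U(s,s')|\le(s/s')^C$ for $0<s'\le s\le1$. Duhamel's formula from $s=0$ therefore gives a flat solution, holomorphic in $\nu$. The same bound shows that the flat solution is unique. Hence each $h(0)$ gives a unique smooth solution, and it is entire in $\nu$.

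\medskip

\textbf{Matching at $y=1$.} Matching values and first derivatives gives a $4\times4$ linear system for $(H(0),h(0))$, with entire coefficients. We check that its determinant is not identically zero.

Suppose that it vanishes at a large negative real $\nu$. We return to the original complex notation. There is then a nonzero function $H=(1+y^2)^\nu f(\sigma)$ on $\R^3$ which solves, at $t=1$,
\[
\nu H+\big(\nabla\Phi-\tfrac x2\big)\cdot\nabla H+i\frac{a_0}R\dv(R\nabla H)+ia'(\ell_0)\Delta Z_0\,\im H=0 .
\]
Multiply by $(R/a_0)\bar H$, integrate and take the real part. The second order term drops out. Both $\Delta Z_0$ and the divergence of $(R/a_0)(\nabla\Phi-x/2)$ are bounded. We get $|\nu|\int|H|^2\le C\int|H|^2$, with $C$ independent of $\nu$. This is a contradiction, so the meromorphic solution $f_\nu$ exists.

\medskip

\textbf{Logarithms.} As in Kondrat'ev's theory \cite{Kon}, we integrate over a small circle around $j$:
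\[
W=\frac{k!}{2\pi i}\oint\frac{\Lambda^\nu f_\nu(\sigma)}{(\nu-j)^{k+1}}\,d\nu .
\]
By the residue theorem $W$ is a finite sum of terms $\Lambda^j(\log\Lambda)^mf(\sigma)$. By \eqref{nu}, $\mathcal LW=\Lambda^{j-1}(\log\Lambda)^kF$. When $F$ is $\R^2$-valued, the real part of $W$ is the required preimage.
\end{proof}

\section{The approximate solution}\label{app}

\begin{pro}\label{approx}
Let $\eta>0$ be small. There are $t_0>0$ and a radial function $Z_a$, smooth on $([0,t_0]\times\R^3)\setminus\{(0,0)\}$ and supported in $|x|\le2\eta$, such that
\begin{align}
&|\partial_x^\alpha(Z_a-Z_0)|\le C_\alpha\Lambda^{(1-|\alpha|)/2}&&\text{for }|x|\le2\eta,\label{close}\\
&\|\mathcal N(Z_a)(t)\|_{H^s}\le C_{s,N}\,t^N&&\text{for all }s,N.\label{flat}
\end{align}
If $\eta$ and then $t_0$ are small enough, $\im Z_a$ takes values in a compact subset of $\ell(I')$, and $\|\im Z_a\|_{L^2}+\|\nabla Z_a\|_{L^2}$ is as small as we wish.
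\end{pro}

\begin{proof}
\textbf{Expansion at the origin.} Insert a formal series $\sum_{j\ge0}Z_j$, with $Z_j\in\mathcal P_j$, into \eqref{Z}. Expand $a$ and $G$ around $\ell_0$, which is a smooth function of $\sigma$. For $j\ge1$, the term in $\mathcal P_{j-1}$ is $\mathcal LZ_j+F_j$, where $F_j\in\mathcal P_{j-1}$ depends only on $Z_0,\dots,Z_{j-1}$. For instance $F_1=G(\ell_0)$. By Lemma \ref{onto}, we can choose the $Z_j$ successively so that all these terms vanish.

Let $\chi$ be a smooth cut-off with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
Z_{\rm in}=Z_0+\sum_{j\ge1}\chi(\Lambda/\lambda_j)Z_j .
\]
If $\lambda_j\to0$ fast enough, then for every $N\ge1$ and for $\Lambda\le1$,
\[
\Big|\partial_t^m\partial_x^\alpha\Big(Z_{\rm in}-\sum_{j<N}Z_j\Big)\Big|\le C_{N,m,\alpha}\,\Lambda^{N-\frac12-m-\frac{|\alpha|}2}.
\]
By Taylor's formula, $\mathcal N(Z_{\rm in})$ and all its derivatives are $O(\Lambda^N)$ near the origin, for every $N$. We say that such a function is \emph{flat at the origin}.

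\medskip

\textbf{Localization.} Let $Z^\flat=\chi(|x|/\eta)Z_{\rm in}$. Then $\mathcal N(Z^\flat)$ is smooth for small $t\ge0$, flat at the origin, and supported in $|x|\le2\eta$. The same is true of $\mathcal N(Z^\flat+Y)$ whenever $Y$ is smooth, flat at the origin, supported in $|x|\le2\eta$ and zero at $t=0$. This is because the derivatives of $Z^\flat$ grow at most like powers of $1/\Lambda$.

We construct radial functions $Y_m(x)$, smooth, flat at $x=0$ and supported in $|x|\le2\eta$, by induction. Suppose that for some $n\ge0$
\[
\mathcal N\Big(Z^\flat+\sum_{1\le m\le n}t^mY_m\Big)=t^nE_n(x)+O(t^{n+1}).
\]
Then $E_n$ is smooth, flat at $x=0$ and supported in $|x|\le2\eta$. The choice $Y_{n+1}=-E_n/(n+1)$ gives the same property at the next order.

By Borel's lemma there is a smooth radial $Y$, supported in $|x|\le2\eta$, whose Taylor series at $t=0$ is $\sum t^mY_m$. It is flat at the origin. Set $Z_a=Z^\flat+Y$. Then $\mathcal N(Z_a)$ is smooth and compactly supported in $x$, and it vanishes to infinite order on $t=0$. This gives \eqref{flat}, and \eqref{close} is clear.

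For the last assertions, note that $Y=O(t)$ in $C^1$ and $Z_{\rm in}-Z_0=O(\Lambda^{1/2})$. The closure of the range of $\ell_0$ is an interval containing $0$, so it is stable under multiplication by $\chi$. Finally, for $t\le\eta^2$, we have $\|\im Z^\flat\|_{L^2}^2+\|\nabla Z^\flat\|_{L^2}^2\le C\eta\log^2\eta$.
\end{proof}

\section{Energy estimates}\label{en}

Let $Z=Z_a+W$ be an $H^\infty$ solution of \eqref{Z} on a subinterval of $(0,t_0]$, and put $\mathcal E=\mathcal N(Z_a)$. We use the rescaled norms
\[
\|W\|_k=\|W(t,\sqrt t\,\cdot)\|_{H^k(\R^3)} .
\]
Fix $\delta_1>0$ so small that the bound $\|W\|_4\le\delta_1$ keeps $\im Z$ in a compact subset of $\ell(I')$. Since $H^4\subset W^{2,\infty}$, this bound also gives
\begin{equation}\label{boot}
|W|+\sqrt t\,|\nabla W|+t|\nabla^2W|\le C .
\end{equation}
Below, $\rho$, $\ell$, $\phi$ and $a=a(\ell)$ refer to the solution $Z$, and $\ell_a=\im Z_a$. For $n\ge2$ define
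\[
\mathcal H_n=t^{-3/2}\int\Big(m_0|W|^2+t^{2n}m_n|\Delta^nW|^2\Big)dx,\qquad m_j=\rho\,a^{2j-1}.
\]
This quantity is equivalent to $\|W\|_{2n}^2$, uniformly in $t$.

\begin{lem}\label{energy}
As long as $\|W\|_4\le\delta_1$, we have for all $n\ge2$ and all $N$
\[
\frac{d\mathcal H_n}{dt}\le\frac{C_n}t\,\mathcal H_n+C_{n,N}\,t^{2N-1},
\]
where $C_n$ does not depend on $N$.
\end{lem}

\begin{proof}
The difference $W$ satisfies
\begin{multline*}
\partial_tW+\nabla Z_a\cdot\nabla W+\tfrac12\nabla W\cdot\nabla W+ia\Delta W\\
=-i\big(a(\ell)-a(\ell_a)\big)\Delta Z_a-\big(G(\ell)-G(\ell_a)\big)-\mathcal E .
\end{multline*}
For $j\in\{0,n\}$, the function $W_j=\Delta^jW$ therefore solves
\begin{equation}\label{Wj}
\partial_tW_j+\nabla Z\cdot\nabla W_j+2ij\,\nabla a\cdot\nabla W_j+ia\Delta W_j=\mathcal R_j .
\end{equation}
We claim that
\begin{equation}\label{rem}
t^{j+1}\|\mathcal R_j\|_0\le C_n\big(\|W\|_{2n}+t\|\mathcal E\|_{2n}\big).
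\end{equation}

To see this, we work in the variable $x/\sqrt t$. In this variable, \eqref{close} shows that $\ell_a$ and all the derivatives of $Z_a$ of positive order are bounded uniformly in $t$. By \eqref{boot}, $W$ is bounded in $W^{2,\infty}$. Moser's estimate gives
\[
\|a(\ell)-a(\ell_a)\|_{H^{2n}}+\|G(\ell)-G(\ell_a)\|_{H^{2n}}\le C_n\|W\|_{H^{2n}} .
\]
This controls the right side of the equation for $W$.

For $j=0$, the only other term is $\frac12\nabla W\cdot\nabla W$, and $\|\nabla W\|_{L^4}^2\le C\|\nabla^2W\|_{L^\infty}\|W\|_{L^2}$. For $j=n$, the other terms are of two types.
\begin{itemize}
\item A bounded coefficient multiplies at most $2n$ derivatives of $W$.
\item The term is a product $\partial^\alpha\nabla^2Q\,\partial^{\alpha'}\nabla^2W$, with $|\alpha|+|\alpha'|=2n-2$, where $Q=W$ or $Q=a(\ell)-a(\ell_a)$.
\end{itemize}
By the Gagliardo--Nirenberg inequalities, a term of the second type is bounded in $L^2$ by
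\[
C\|\nabla^2Q\|_{L^\infty}\|W\|_{H^{2n}}+C\|\nabla^2W\|_{L^\infty}\|Q\|_{H^{2n}}\le C_n\|W\|_{H^{2n}} .
\]
This proves \eqref{rem}.

The weights are chosen, as in \cite{BDD}, so that
\[
m_j\big((\nabla\ell+2j\nabla a)\cdot\nabla W_j+a\Delta W_j\big)=\dv(\rho a^{2j}\nabla W_j).
\]
Multiply \eqref{Wj} by $m_j\overline{W_j}$, integrate and take the real part. These terms drop out, and we are left with
\[
\frac d{dt}\int m_j|W_j|^2=\int\big(\partial_tm_j+\dv(m_j\nabla\phi)\big)|W_j|^2+2\re\int m_j\overline{W_j}\,\mathcal R_j .
\]
Since $m_j$ is a function of $\rho$, the continuity equation gives
\[
|\partial_tm_j+\dv(m_j\nabla\phi)|\le C_n|\Delta\phi|\le C_n/t .
\]
The lemma follows from \eqref{rem} and \eqref{flat}.
\end{proof}

\section{Conclusion}\label{concl}

\textbf{Proof of Theorem \ref{precise}.} Take a sequence $t_k\downarrow0$, and let $Z^k=Z_a+W^k$ be the solution of \eqref{Z} with $W^k(t_k)=0$. Choose $N$ with $2N>C_n$ and integrate the inequality of Lemma \ref{energy}. As long as $\|W^k\|_4\le\delta_1$, we get
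\begin{equation}\label{final}
\|W^k(t)\|_{2n}\le C'_{n,N}\,t^N ,
\end{equation}
with a constant independent of $k$.

Take $n=2$, and choose $T\le t_0$ so that $C'_{2,N}T^N\le\delta_1/2$. By continuity, \eqref{boot} and Proposition \ref{local}, the solution $Z^k$ exists on $[t_k,T]$ and satisfies $\|W^k\|_4\le\delta_1$ there. So \eqref{final} holds on $[t_k,T]$ for all $n$ and all large $N$.

The equation then bounds the time derivatives of $W^k$. A subsequence converges in $C^\infty_{\rm loc}((0,T]\times\R^3)$. The limit gives a radial solution $Z=Z_a+W\in C((0,T];H^\infty)$ of \eqref{Z}, with
\[
\|W(t)\|_{H^s}=O(t^N)\qquad\text{for all }s,N .
\]
We return to the original direction of time by setting
\[
\rho(t)=\ell^{-1}\big(\im Z(T-t)\big),\qquad u(t)=-\nabla\re Z(T-t).
\]
Property 1) follows from \eqref{close}, and property 2) from the choice of $\delta_1$. The solution is smooth up to $t=T$ for $x\neq0$ because $Z_a$ is. The two limits in 3) follow from 1). They are positive because $R$ is nonconstant, and so is $\Phi$ by the first equation of \eqref{prof}. The data are small in $H^1\times L^2$ by Proposition \ref{approx}, if $\eta$ and then $T$ are small.\qed

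\medskip

\textbf{Proof of Theorem \ref{main}.} Recall that $\bar\rho=1$ and $K_0(1)=1$. Apply Proposition \ref{profile} with a parameter $\delta'$ much smaller than $\delta$. Extend the resulting law to a smooth function $K_1$ on a slightly larger open interval $I'\subset(1-2\delta',1+2\delta')$, with $|K_1-1|\le2\delta'$. Set
\[
K=\chi_3K_1+(1-\chi_3)K_0,
\]
where $\chi_3\in C_c^\infty(I')$ satisfies $0\le\chi_3\le1$ and equals $1$ on $I$. If $\delta'$ is small, then $K>0$, $\sup|K-K_0|\le\delta$, and $K=K_0$ outside $(1-\delta,1+\delta)$. The law $K$ has an admissible profile with values in $I$, and Theorem \ref{precise} gives the required solution for every $g$.\qed

\end{document}
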